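\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title{Lagrangian cobordism and the Casson invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
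\maketitle
\tableofcontents

\section{Introduction}

Biran and Cornea showed in \cite{BC1} that Floer theory constrains
embedded Lagrangian cobordisms. An exact cobordism with two ends is a
mod $2$ homology cobordism, and its ends are isomorphic in the Fukaya
category \cite{BC2,Ta}. They conjectured that such a cobordism is always
Hamiltonian isotopic to a Lagrangian suspension (see \cite{Su}). In
particular, every smooth invariant should take the same value on the two
ends.

The restrictions found so far come from holomorphic discs. They concern
homology with local coefficients, fundamental groups and Whitehead
torsion \cite{Su,BS}. For three-dimensional ends they are satisfied by
every simply connected homology cobordism, for instance by the complement
of a ball in a Mazur manifold.

In this paper we obtain a restriction of a different kind from curves of
genus one. In a Weinstein six-manifold with $c_1=0$, rational homology
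spheres joined by an exact Lagrangian cobordism have the same
Casson--Walker invariant. This invariant is not preserved by smooth
homology cobordism, so the Lagrangian relation is strictly finer than the
smooth one.

The reason is a statement about the Fukaya category itself. The two-loop
term of perturbative Chern--Simons theory, taken with the framing supplied
by the ambient manifold, depends only on the isomorphism class of the
Lagrangian as an object of that category.

\section{Main results}

\subsection{Setting}

Throughout, $M$ is a connected Liouville manifold of finite type and real
dimension $6$. We assume that $c_1(M)=0$ and fix a trivialization of the
canonical bundle. Coefficients are rational unless stated otherwise.

\subsubsection{Branes and cobordisms}
A \emph{brane} is a closed connected exact Lagrangian with a grading and a
spin structure. The grading orients it. A \emph{$\Q$-sphere} is a closed
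three-manifold with the rational homology of $S^3$; every exact Lagrangian
$\Q$-sphere underlies a brane. Two branes are \emph{isomorphic} if there are
mutually inverse classes in $HF^0(L_0,L_1)$ and $HF^0(L_1,L_0)$.

An \emph{exact Lagrangian cobordism} $(V;L_0,L_1)$ is a compact embedded
exact Lagrangian $V\subset([0,1]\times\R)\times M$ that agrees, near
$\{i\}\times\R\times M$, with the product of a horizontal segment and $L_i$,
and has no other boundary. The ends $L_i$ are closed and connected.

\subsubsection{Framings}
We write $\lambda$ for the Casson--Walker invariant of an oriented
$\Q$-sphere, normalized to equal Casson's invariant on integral homology
spheres. The Hirzebruch defect of a positive framing $\tau$ of $L$ is
\[ h(\tau)=p_1(X,\tau)-3\sigma(X)\in\Z, \]
where $X$ is any compact oriented four-manifold with boundary $L$.

A framing of a Lagrangian $L$ is also a complex trivialization of $TM|_L$.
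For two framed Lagrangians put
\[ (\mathbf M,\mathbf L)=
\bigl([0,1]\times M,\ \{0\}\times L_0\cup\{1\}\times L_1\bigr). \]
The framings define a relative Chern class
$c_2(\tau_0,\tau_1)\in H^4(\mathbf M,\mathbf L)$. An isomorphism between two
branes gives a class $C\in H_4(\mathbf M,\mathbf L)$ with
$\partial C=[L_1]-[L_0]$. It is swept out by the discs whose two corners are
the isomorphism and its inverse; see \S\ref{sb:C}.

\subsection{Statement of the results}

\subsubsection{Cobordism invariance}
\begin{thm}\label{t:cob}
Suppose that $c_2(M)=0$ in $H^4(M;\Q)$, as is the case when $M$ is
Weinstein. Let $(V;L_0,L_1)$ be an exact Lagrangian cobordism, with $L_0$ a
$\Q$-sphere. Then $V$ is orientable, $L_1$ is a $\Q$-sphere and, for
orientations with $\partial V=L_1-L_0$,
\[ \lambda(L_0)=\lambda(L_1). \]
\end{thm}

For example, a Brieskorn homology sphere other than $S^3$ is never exact
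Lagrangian cobordant to $S^3$ in such a manifold, although infinitely many
of them bound contractible four-manifolds.

\subsubsection{Isomorphic branes}
\begin{thm}\label{t:main}
Let $L_0,L_1\subset M$ be isomorphic branes which are $\Q$-spheres. For any
positive framings $\tau_0,\tau_1$,
\begin{equation}\label{eq:main}
\bigl(24\lambda(L_1)+h(\tau_1)\bigr)-\bigl(24\lambda(L_0)+h(\tau_0)\bigr)
=-\langle c_2(\tau_0,\tau_1),C\rangle .
\end{equation}
\end{thm}

If $M$ is Weinstein it has the homotopy type of a three-complex, so $TM$
has a complex trivialization $\Phi$. Let $d(\tau,\Phi)$ be the second Chern
number of $TM$ over $[0,1]\times L$, relative to $\Phi$ at $0$ and to $\tau$
at $1$. The integer $h_\Phi(L)=h(\tau)+d(\tau,\Phi)$ does not depend on
$\tau$, and the Chern number in \eqref{eq:main} equals
$d(\tau_1,\Phi)-d(\tau_0,\Phi)$. Hence:

\begin{cor}\label{c:W}
If $M$ is Weinstein, then $24\lambda(L)+h_\Phi(L)$ depends only on the
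isomorphism class of the $\Q$-sphere brane $L$.
\end{cor}

The proof uses the moduli space of one-holed tori, which has dimension
three. At one end the boundary shrinks and a closed torus splits off. This
end contributes $c_2$. At the other end the surface is pinched along arcs.
We continue across these degenerations by inserting propagators at the
nodes, and arrive at two discs joined by three propagators. This is the
$\Theta$-graph, which computes $\lambda$. The main work is to change the
boundary condition from $L_0$ to $L_1$ compatibly with all degenerations.
We do so by dividing the boundary into arcs labelled $0$ and $1$, and using
that the space of labelled subdivisions of a circle is contractible.

\subsection{Comments and earlier work}

The relation between open strings and Chern--Simons theory is due to Witten
\cite{Wi}. It has been developed mathematically by Fukaya \cite{Fu},
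Iacovino \cite{Ia} and Ekholm--Shende \cite{ES}, among others. The use of
propagators at boundary nodes appears in \cite{Ia,CFL}; see also \cite{CM}.
The idea that the open sector controls closed invariants of higher genus is
Costello's \cite{Co}. A chain-level theory in all genera for one Lagrangian
is constructed by Hirschi--Hugtenburg \cite{HH}. We use none of these
results directly, but they are the source of the method.

Other topological consequences of an isomorphism of branes concern bordism
classes \cite{PS} and simple homotopy type \cite{Ki}. Those arguments are in
genus zero.

We do not prove that the ends in Theorem~\ref{t:cob} are diffeomorphic. The
hypothesis $c_1(M)=0$ is used in an essential way: it makes the index in
\eqref{eq:index} depend only on the type of the domain.

\section{A quick review of Floer theory and of the
\texorpdfstring{$\Theta$}{Theta}-invariant}

From now until \S\ref{sb:pfmain}, $L_0$ and $L_1$ are as in
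Theorem~\ref{t:main}. After a Hamiltonian isotopy they are transverse.

\subsection{The Floer algebra of the pair}\label{sb:floer}

Fix a compatible almost complex structure $J$, of contact type at infinity,
and a generic family $J_t$ with $J_0=J_1=J$. It defines $CF(L_0,L_1)$, and
$J_{1-t}$ defines the dual complex $CF(L_1,L_0)$. For $(L_i,L_i)$ we use
chains on $L_i$, graded by codimension. Choose points $\infty_i\in L_i$
outside $L_0\cap L_1$.

Let $e_{ii}=L_i$, and let $e_{01},e_{10}$ be cocycles representing the
isomorphism and its inverse. Let $v_{ii}=\infty_i$, and for $i\ne j$ let
$v_{ij}$ represent $v_{ii}e_{ij}$. The trace pairing is cyclically
symmetric, so in cohomology
\[ e_{ij}e_{jk}=e_{ik},\qquad e_{ij}v_{jk}=v_{ij}e_{jk}=v_{ik},\qquad
\operatorname{tr}v_{ii}=1 . \]
The classes $e_{ij},v_{ij}$ have degrees $0,3$ and form a basis of
$HF(L_i,L_j)$. Colliding marked points and pinching arcs gives the
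following two facts.
\begin{enumerate}
\item[(F1)] The count of solutions on a fixed disc, with one input $v_{ij}$
and all other inputs among the $e_{kl}$, is $1$.
\item[(F2)] The count on a fixed annulus with all inputs among the $e_{kl}$
is, up to sign, the Euler characteristic of some $HF(L_i,L_j)$. It is
therefore $0$.
\end{enumerate}

Let $\Delta_{ii}\subset L_i\times L_i$ be the diagonal and put
$\Pi_{ii}=L_i\times\infty_i+\infty_i\times L_i$. Let
$\Delta_{01}\in CF(L_0,L_1)\otimes CF(L_1,L_0)$ correspond to the identity
map, and let $\Pi_{01}$ be the cohomologous signed sum of
$e_{01}\otimes v_{10}$ and $v_{01}\otimes e_{10}$. Choose $P_{ij}$ with
\[ \partial P_{ij}=\Delta_{ij}-\Pi_{ij}. \]
Any choice of $P_{01}$ will do. We now specify $P_{ii}$.

\subsection{Propagators}\label{sb:theta}

Let $L$ be an oriented $\Q$-sphere with a point $\infty$. Identify a small
neighbourhood of $\infty$, preserving orientation, with a neighbourhood of
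$B=\{|x|\ge1\}\cup\{\infty\}$ in $S^3=\R^3\cup\{\infty\}$. Put $r(p)=|p|$ on
$B$ and $r=1$ elsewhere. Choose a framing $\tau^\infty$ of
$L\setminus\infty$ that is standard in this neighbourhood.

The space $C_2(L)$ of pairs of distinct points of $L\setminus\infty$ has the
rational homology of $S^2$. Its end has a collar $N$ consisting of the pairs
$(p,q)$ of three kinds: both points lie in $B$; one of $r(p),r(q)$ is at
least three times the other; or $(p,q)$ is close to the diagonal. Let
$\varphi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1/3]$ and to $1$
on $[1/2,\infty)$. On pairs of the first two kinds let $G(p,q)\in S^2$ be the
direction of
\[ \varphi\bigl(r(q)/r(p)\bigr)\,q-\varphi\bigl(r(p)/r(q)\bigr)\,p . \]
Near the diagonal let $G(p,q)$ be the direction of the small vector $\xi$
for which the time-one flow of $\tau^\infty\xi$ takes $p$ to $q$. These
definitions agree on overlaps. At infinity, $G:N\to S^2$ is homotopic to the
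usual Gauss map.

For $a\in S^2$, a \emph{propagator} $P_a$ is a locally finite rational
four-cycle in $C_2(L)$ that equals $G^{-1}(a)$ in $N$. Its closure in
$L\times L$ is a chain with boundary $\pm(\Delta-\Pi)$, where the sign is
universal. If three directions are not all equal, the triple intersection
number of the corresponding propagators is an invariant
$\Theta(L,\tau^\infty)$. We use the following theorem of Kuperberg--Thurston
\cite{KT}, extended to $\Q$-spheres by Lescop; see \cite[\S2]{Le1} and
\cite{Le2}.

\begin{thm}\label{t:KT}
$\Theta(L,\tau^\infty)=6\lambda(L)+\frac14p_1(\tau^\infty)$. Here
$p_1(\tau^\infty)$ is the relative Pontryagin number of a signature zero
cobordism, rel boundary, from the standardly framed unit ball to
$(\overline{L\setminus B},\tau^\infty)$.
\end{thm}

Since $\pi_2(SO(3))=0$, the standard framing of $\{r\le2000\}\subset S^3$
extends over $\infty$. Fix one extension. It turns $\tau^\infty$ into a
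framing $\tau$ of $L$ that agrees with $\tau^\infty$ on $\{r\le2000\}$. Call
such framings \emph{special}, and write $\Theta(L,\tau)$ for
$\Theta(L,\tau^\infty)$. Gluing $[0,1]\times B$ to the cobordism in
Theorem~\ref{t:KT} gives
\begin{equation}\label{eq:KT}
4\Theta(L,\tau)=24\lambda(L)+h(\tau)+\text{a universal constant}.
\end{equation}

Fix $a\in S^2$ and let $\iota$ exchange the factors of $L\times L$. Then
$\iota_*P_a$ is a propagator for $-a$. Put $P=\frac12(P_a+\iota_*P_a)$, and
let $\rho\subset B$ be the closure of $B\cap\R a$. By construction:
\begin{enumerate}
\item[(P1)] In $B\times B$ the chain $P$ does not depend on $L$.
\item[(P2)] Where $r(p)>3r(q)$, the condition $(p,q)\in P$ means $p\in\rho$.
It does not involve $q$.
\end{enumerate}

We apply this to $L_0$ and $L_1$, with special framings $\tau_i$, and set
$P_{ii}=\pm P$. Extend $\tau_i$ to compactly supported vector fields
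$X^i_1,X^i_2,X^i_3$ on $M$. The two copies of $B$ have symplectomorphic
Weinstein neighbourhoods. We choose $J$ and the vector fields to agree under
this identification, and denote both neighbourhoods by $U$.

\section{Chains of bordered curves}

\subsection{The complex}

Let $I$ be $\{0,1\}$ or a one-point set. A \emph{curve} is a connected stable
nodal bordered Riemann surface with boundary marked points \cite{Li}. Words
such as disc, annulus and boundary circle refer to its smoothing. Each
boundary circle must contain a marked point. The arcs between marked points
are labelled by $I$, and each marked point is either \emph{light} or
\emph{heavy}. Light points will carry the inputs $e_{ij}$ and heavy points
the inputs $v_{ij}$. The expected dimension of the space of solutions on a
fixed curve is then
\begin{equation}\label{eq:index}
-3w,\qquad\text{where}\quad w=\#\{\text{heavy points}\}-\chi .
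\end{equation}
We call $w$ the \emph{weight}. We use three types of curves of weight one:
\begin{itemize}
\item[(T)] one-holed tori with no heavy point;
\item[(A)] annuli with one heavy point;
\item[(D)] discs with two heavy points.
\end{itemize}
For a fixed pattern $\gamma$ of marked points and labels, the moduli space
$\Mbar_\gamma$ is a compact orbifold with corners. Its boundary consists of
the curves with a boundary node. Interior nodes occur in codimension two. A
\emph{neck} is an interior node whose vanishing cycle is parallel to a
boundary circle.

Let $n$ be a boundary node of a curve $\Sigma$ of one of these types.
Separate its two branches, and declare one of the two new marked points
heavy and the other light. This can be done in two ways, and both preserve
the total weight. Keep a result if it is connected. If it is disconnected,
keep it only if one component is a disc with exactly one heavy point, and
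delete that disc. Let $\cut_n\Sigma$ be the formal sum of the results kept.
Each is again of type T, A or D.

Let $\mathfrak o(\Sigma)$ be the orientation line of the operator $\dbar$ on
maps $(\Sigma,\partial\Sigma)\to(\C^3,\R^3)$ that vanish at the heavy points.
For a disc with one heavy point this operator is invertible. Replacing the
oriented diagonal of $\R^3\times\R^3$ at $n$ by $\R^3\times0$ or
$0\times\R^3$ therefore identifies $\mathfrak o(\Sigma)$ with the orientation
line of each term of $\cut_n\Sigma$. This fixes all signs below.

\begin{dfn}
A \emph{generator} consists of:
\begin{enumerate}
\item a continuous family $\sigma$ of curves of type T, A or D over a
$j$-simplex, which is smooth and of constant nodal type on each open face;
\item a set $S$ of boundary nodes that are present over the whole simplex;
\item an orientation of the \emph{cell}
$(\text{simplex})\times[0,1]^S$, twisted by $\mathfrak o$.
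\end{enumerate}
Its degree is $j+|S|$. Let $\cD^I$ be the vector space spanned by the
generators, with isomorphic generators identified and reversal of
orientation acting by $-1$. Put
\[ d(\sigma,S)=(\partial\sigma,S)+\sum_{n\in S}\pm
\bigl[(\cut_n\sigma,S\setminus n)-(\sigma,S\setminus n)\bigr]. \]
The terms in brackets correspond to the facets $t_n=1$ and $t_n=0$ of the
cell, with their boundary orientations. A term of $\cut_n\sigma$ is omitted,
as degenerate, if the deleted disc contains a node of $S$.
\end{dfn}

We have $d^2=0$, because cuts at different nodes commute, and because a disc
with one heavy point splits at a node into two such discs in exactly one
way. The generators whose curves all have a neck span a subcomplex
$\cN^I\subset\cD^I$.

Define complexes $\cB^I$ and $\cB_v^I$ in the same way, from discs with an
interior marked point, the \emph{centre}, and with no heavy point or one
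heavy point respectively. In a cut we keep only the term that deletes a disc
with one heavy point not containing the centre. Attaching curves at their
centres gives a chain map
\begin{equation}\label{eq:neck}
\bigl(C_*(\Mbar_{1,1})\otimes\cB^I\bigr)\oplus
\bigl(\cB_v^I\otimes\cB^I\bigr)\longrightarrow\cN^I .
\end{equation}

\subsection{Counting solutions}

Take $I=\{0,1\}$. On a curve we consider the equation $(du)^{0,1}=\nu$ for a
domain-dependent compatible almost complex structure. Arcs labelled $i$ are
mapped to $L_i$. The inhomogeneous term $\nu$ is compactly supported in $M$
and vanishes near marked points and nodes. The almost complex structure is
$J_t$ on strip-like ends at the points where two different labels meet. It
is $J$ near the other special points and outside a compact subset of $M$.

Between two arcs labelled $i$, a light point imposes no condition and a heavy
point is mapped to $\infty_i$. Between different labels, $u$ converges to a
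point of $L_0\cap L_1$ and is weighted by the coefficient of that point in
$e_{ij}$ or $v_{ij}$. At nodes outside $S$ the two branches match. At
$n\in S$ we require the coordinate $t_n$, together with the values of $u$ on
the two branches, to lie on the relative cycle
\begin{equation}\label{eq:edge}
[0,\tfrac12]\times\Delta_{ij}-\{\tfrac12\}\times P_{ij}
+[\tfrac12,1]\times\Pi_{ij}.
\end{equation}
For $t_n>\frac12$ we interpret this condition by replacing the curve with
$\cut_n\Sigma$.

Thus a cell is divided into \emph{pieces}, according to the position of each
$t_n$ relative to $\frac12$ and to the terms chosen in the cuts. A node that
has not been deleted and has $t_n=\frac12$ is called a \emph{$P$-node}. A
piece with $l$ $P$-nodes in a cell of degree $k$ has $k-l$ parameters. Its
solution space has expected dimension $k-3$, since $P_{ij}$ is one dimension
larger than $\Delta_{ij}$.

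The solution spaces are oriented as in \cite[\S11]{Se} and
\cite[Ch.~8]{FOOO}. Cap the strip-like ends with orientation operators and
trivialize the boundary condition using the spin structures. By the gradings
this extends to a trivialization of $u^*TM$ compatible with the volume form,
uniquely up to homotopy. This identifies the orientation line of the problem
with $\mathfrak o(\Sigma)$, compatibly with gluing.

Let $\mathcal G$ be a finite set of generators closed under taking faces.
\emph{Data} on $\mathcal G$ are families of strip-like ends, almost complex
structures and terms $\nu$ over the cells. They are required to be continuous
in the sense of gluing, and to restrict on each facet to the data of the
corresponding generator. On a degenerate facet they are pulled back from a
generator of lower degree. Since generators can have automorphisms, we allow
data with finitely many rationally weighted branches. Data are \emph{regular}
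if all solution spaces are cut out transversely over all open faces of all
pieces. We require this also for each union of components of the curves
obtained by separating nodes, including the terms discarded in a cut.

For regular data and $g\in\mathcal G$ of degree $3$, let $\Omega(g)$ be the
weighted count of solutions over all pieces of its cell.

\begin{prop}\label{p:cocycle}\
\begin{enumerate}
\item[i.] Generic data are regular. Regular data on a subset closed under
faces extend to regular data on $\mathcal G$.
\item[ii.] For regular data, $\Omega(dg)=0$ for every $g\in\mathcal G$ of
degree $4$.
\item[iii.] Let $c$ be a three-chain, with data that have no solutions over
$dc$. Then $\Omega(c)$, computed after a small generic perturbation, depends
only on the data over $dc$.
\end{enumerate}
\end{prop}

\begin{proof}
The choices form a contractible space, so data extend by induction on the
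degree, averaging over automorphisms at each step. All domain components are
stable, and $\nu$ can be varied freely on each. (On a closed component we let
its support contain the images of the bordered components.) The Sard--Smale
theorem then gives (i).

Exactness bounds the energy and excludes sphere and disc bubbles. The maximum
principle confines the solutions to a compact set. So a sequence of solutions
can degenerate only through its domains or by breaking off Floer strips. We
need only the usual gluing theorems for regular solutions: at interior nodes
\cite{RT}, at boundary nodes \cite{BC3}, and along strip-like ends \cite{Se}.
Over a cell of degree $4$, the one-dimensional solution spaces have ends of
three kinds.

First, there are ends over the facets of the cell. They contribute
$\Omega(dg)$. Degenerate facets and faces of higher codimension carry no
solutions.

Second, a strip can break off at a marked point, or at a node that carries
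$\Delta_{01}$. These ends cancel because the inputs and $\Delta_{01}$ are
cocycles.

Third, there are ends on a wall $t_n=\frac12$. The piece $t_n<\frac12$
contributes the solutions with condition $\Delta$ at $n$. The piece
$t_n=\frac12$ contributes those with condition $-\partial P=\Pi-\Delta$. Their
sum counts solutions on the two curves obtained by separating $n$. Suppose
that such a curve is disconnected. If one component has weight $-1$, or has
weight $0$ and contains a $P$-node, then it has positive index for fixed
parameters. The other component, with all parameters allowed to vary, then
has negative expected dimension, so there are no solutions. In the remaining
case one component has weight $0$ and no $P$-node. It contributes the factor
$1$ if it is a disc and $0$ if it is an annulus, by (F1) and (F2). Hence the
sum equals the count on $\cut_n\Sigma$, and it cancels the end of the piece
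$t_n>\frac12$. This proves (ii).

For (iii), apply the same argument to a generic homotopy between two choices.
By compactness there are still no solutions over $dc$ if the perturbations
are small.
\end{proof}

\subsection{The homology of the complex}

Let $R(S^1)$ be the space of non-empty finite subsets of the circle with
complementary arcs labelled by $I$. An arc whose length tends to zero
disappears, and we use the direct limit topology with respect to the number
of points. Define $R[0,1]$ similarly from finite, possibly empty, subsets of
$(0,1)$. It has one $k$-cell for each sequence of $k+1$ labels.

\begin{lem}\label{l:ran}
The spaces $R[0,1]$ and $R(S^1)$ are weakly contractible.
\end{lem}

\begin{proof}
Overwriting $[0,s]$ by a single arc with a fixed label, for $0\le s\le1$,
contracts $R[0,1]$. On the circle, the same formula is a null-homotopy of the
map that adds a fixed base point to the subset. The space of non-empty finite
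subsets of $S^1$ is weakly contractible \cite{Tu}. So over a compact family of
configurations we can deform the underlying subset $F$ to the base point
through subsets $F_s$. Subdividing the original configuration at $F_s$ gives a
homotopy from the identity to the map that adds the base point.
\end{proof}

Let $\cM_T$ be the moduli space of unmarked one-holed tori, with a
non-separating interior node allowed. It is a connected oriented
three-dimensional orbifold without boundary.

\begin{prop}\label{p:homology}
The following hold, compatibly with forgetting the labels.
\begin{enumerate}
\item[i.] $H_*(\cB^I)=H_*(\C P^\infty)$ and $H_*(\cB^I_v)=\Q$, and
\eqref{eq:neck} is a quasi-isomorphism. In particular $H_3(\cN^I)=0$.
\item[ii.] Forgetting the light points identifies $H_3(\cD^I/\cN^I)$ with the
Borel--Moore group $H_3^{BM}(\cM_T)=\Q$.
\end{enumerate}
\end{prop}

\begin{proof}
Cutting a non-separating node changes type T to A, and A to D. Cutting a
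separating node preserves the type. Thus $\cD^I/\cN^I$ has a filtration with
quotients $\gr_T,\gr_A,\gr_D$.

Let $K$ be one of $\cB^I,\cB_v^I,\cN^I,\gr_T,\gr_A$. In each of these, cutting
a separating node gives a single term: the marked points on a disc are merged
into one point. The line $\mathfrak o$ has an orientation compatible with
merging. For type T it comes from the intersection form on $H^1(\Sigma)$, and
for type A from the distinguished boundary circle.

Form a space $|K|$ by gluing the coarse moduli spaces along these merging
maps. For $\gr_T$ and $\gr_A$, also collapse to a base point all curves with a
neck or a non-separating boundary node. Send a generator with $S=\emptyset$ to
its singular simplex in $|K|$, and all other generators to zero. This is a
chain map to the chains of $|K|$, taken relative to the base point if there is
one.

It is a quasi-isomorphism. To see this, filter both sides by the number of
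marked points. For a fixed simplex, the subsets $S$ of its persistent boundary
nodes form an acyclic complex, unless there are no such nodes. So on both
sides the graded pieces compute the homology of the relevant moduli spaces
relative to their boundaries and, for $\gr_T$ and $\gr_A$, to the loci with a
neck.

Now $|\cB^I|=R(S^1)/S^1$, where the action has finite stabilizers, and
$|\cB_v^I|=R[0,1]$. The space $|\cN^I|$ is the disjoint union of
$\Mbar_{1,1}\times|\cB^I|$ and $|\cB_v^I|\times|\cB^I|$. Together with
Lemma~\ref{l:ran} this proves (i).

Away from the base point, $|\gr_T|$ fibres over the orbifold $\cM_T$ with fibre
$R(S^1)$. Similarly $|\gr_A|$ fibres over the interval $(0,\infty)$ of moduli
of annuli, with fibre $R[0,1]\times R(S^1)$. These maps are proper once the
number of points is bounded. Passing to the limit in their Leray spectral
sequences and using Lemma~\ref{l:ran}, we obtain
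\[ H_*(\gr_T)=H_*^{BM}(\cM_T),\qquad H_j(\gr_A)=0\quad(j\ne1). \]

It remains to show that $H_j(\gr_D)=0$ for $j\ge1$. We may order the two heavy
points, since $\gr_D$ is the complex of $\Z_2$-coinvariants of the ordered
version. Discs with $k$ light points on one side, $l$ on the other, and given
labels form an associahedron of dimension $k+l-1$. Filtering by $k+l$ reduces
the complex to one that is defined over $\Z$ and has one generator for each
associahedron. Its differential merges two adjacent light points, or merges a
light point into an adjacent heavy point. Modulo $2$ this is the cellular
complex of $R[0,1]\times R[0,1]$ relative to its vertices, shifted down by
one. By Lemma~\ref{l:ran} it is acyclic in degrees $j\ge1$. It has finite rank
in each degree, so the same holds over $\Q$. This proves (ii).
\end{proof}

\subsection{A universal three-chain}\label{sb:Z}

When $I$ is a point we omit it from the notation. For an unlabelled chain $c$
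we write $c_i$ for the chain with all arcs labelled $i$.

Let $\delta\in\cB$ be the disc with one light point, and $\eta\in\cB_v$ the
disc with one heavy point and no light point. Let $\zeta$ be a cycle
generating $H_2(\cB)$. Let $z$ be a fundamental cycle of $\Mbar_{1,1}$, and
$z'$ a smooth torus. By Proposition~\ref{p:homology} there is a chain
$Z\in\cD_3$ that generates $H_3(\cD/\cN)$ and satisfies
\begin{equation}\label{eq:dZ}
dZ=b\,z\times\delta+c\,z'\times\zeta+c'\,\eta\times\zeta
\end{equation}
for some $b,c,c'\in\Q$. We fix $Z$ once and for all. It does not depend on $M$
or on the Lagrangians.

By the same proposition there are labelled chains
$\delta_{01},\eta_{01},\zeta_{01}$ with boundaries $\delta_1-\delta_0$,
$\eta_1-\eta_0$ and $\zeta_1-\zeta_0$. For any such chains put
\begin{equation}\label{eq:Y}
Y=b\,z\times\delta_{01}+c\,z'\times\zeta_{01}
+c'\,(\eta_{01}\times\zeta_0+\eta_1\times\zeta_{01}).
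\end{equation}
Then $Z_1-Z_0-Y$ is a cycle in $\cD^{\{0,1\}}$. Its class modulo
$\cN^{\{0,1\}}$ is zero, as we see by forgetting the labels. Since
$H_3(\cN^{\{0,1\}})=0$, it is a boundary. By Proposition~\ref{p:cocycle},
\begin{equation}\label{eq:ZY}
\Omega(Z_1)-\Omega(Z_0)=\Omega(Y)
\end{equation}
for any data over $dZ_0$ and $dZ_1$ that have no solutions. Each of the three
terms may be computed with any extension of these data.

A \emph{theta generator} is a single curve of type T with a set $S$ of three
nodes that separate it into two discs, each node joining the two discs. The
centre of its cell is its \emph{theta piece}. Forgetting the light points turns
all these curves into the same curve $\Sigma_\Theta$. We orient all theta
generators by pulling back one orientation from $\Sigma_\Theta$. Let $\kappa$
be the sum of their coefficients in $Z$.

\begin{lem}\label{l:kappa}
$\kappa\ne0$.
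\end{lem}

\begin{proof}
Add to $\cM_T$ the curves with boundary nodes, and attach a collar by giving
each such node a coordinate $t\in[0,1)$. Let $\cM^+$ be the one-point
compactification of the result. Map the cell of a generator of type T to
$\cM^+$ as follows. Forget the light points and stabilize. Give each remaining
boundary node the largest $t_n$ among the non-separating nodes $n\in S$ that
map to it, or $0$ if there are none. A curve with a neck, or with some
coordinate equal to $1$, goes to the base point.

Up to degenerate cells, this takes $Z$ to a three-cycle. Collapsing the collar
recovers the class in Proposition~\ref{p:homology}(ii), so the cycle has
non-zero degree. Compute the degree at a generic point of the collar cube over
$\Sigma_\Theta$. Only theta generators cover this point, and they all do so
with the same multiplicity. So the degree is a multiple of $\kappa$.
\end{proof}

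\section{The count on one Lagrangian}\label{s:local}

In this section we compute the left side of \eqref{eq:ZY}.

\subsection{Small perturbations}

Let $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ be a $\C^3$-valued $(0,1)$-form on a
curve, vanishing near the special points. When all arcs are labelled $i$, we
use the structure $J$ and the term
\begin{equation}\label{eq:nu}
\nu=\varepsilon\sum_k\alpha_kX_k^i .
\end{equation}
A \emph{cluster} of a curve in a piece is a connected component of what is
obtained by separating all $P$-nodes. On a cluster $\Sigma$, the operator
$\dbar$ on maps $(\Sigma,\partial\Sigma)\to(\C^3,\R^3)$ has kernel $\R^3$. Its
cokernel has dimension $0$, $3$ or $6$, according as $\Sigma$ is a disc, an
annulus or a one-holed torus. Let $[\alpha]$ be the class of $\alpha$ in the
cokernel.

\begin{lem}\label{l:rescale}
Let $(\Sigma,\alpha)$ range over a compact family of clusters. Every sequence
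of solutions with $\varepsilon\to0$ has a subsequence converging uniformly to
a point of $L_i$. After recentring at a boundary value and rescaling by
$\varepsilon^{-1}$ in the frame $\tau_i$, it converges to a solution of
\[ \dbar\xi=\alpha,\qquad \xi:(\Sigma,\partial\Sigma)\to(\C^3,\R^3) \]
on the limit curve. In particular there are no solutions for small
$\varepsilon$ if $[\alpha]$ vanishes nowhere in the family.
\end{lem}

\begin{proof}
Exactness gives $\int u^*\omega=0$, so the energy identity gives
$\int|du|^2=O(\varepsilon^2)$. In the rescaled metrics the energies and the
inhomogeneous terms are bounded, and the targets converge to $(\C^3,\R^3)$.
Apply Gromov compactness. There are no bubbles, because $(\C^3,\R^3)$ contains
no non-constant holomorphic spheres or discs.
\end{proof}

The same proof applies to closed curves that meet a fixed compact set. On a
disc the constant maps are regular solutions for $\varepsilon=0$. Hence, for
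small $\varepsilon$, evaluation at any boundary point is a diffeomorphism from
the space of unconstrained solutions to $L_i$.

We now choose $\alpha$ over the cells of $Z$, starting with $dZ$. On $z$ we
choose $[\alpha]$ nowhere zero, which is possible since the cokernel has rank
$6$. On $z'$ we take $[\alpha_1]\ne0$ and $\alpha_2=\alpha_3=0$. On $\delta$ and
$\zeta$ we take $\alpha=0$. On $\eta$ we choose $\alpha$ so that the value of
$\xi$ at the centre is not real. Then the cluster containing the neck always
has $[\alpha]\neq0$. So there are no solutions over $dZ_i$ for small
$\varepsilon$.

Extend $\alpha$ generically over $Z$. The following then hold on the closure of
every piece.
\begin{enumerate}
\item[(G1)] $[\alpha]\ne0$ on every cluster that is not a disc, except possibly
on pieces of type A without $P$-nodes.
\item[(G2)] If a disc cluster in a piece of type T contains both branches
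$n_\pm$ of a $P$-node, then $\xi(n_+)-\xi(n_-)\notin\R a$.
\item[(G3)] On a theta piece, number the nodes $n_1,n_2,n_3$ and let $\xi,\xi'$
be the solutions on the two discs that vanish at $n_1$. Then
$\xi'(n_2)-\xi(n_2)\notin\R a$.
\end{enumerate}
Indeed, in (G1) either the cokernel has rank $6$, or it has rank $3$ and the
piece has at most two parameters. In (G2) there are at least two $P$-nodes,
hence at most one parameter, while the excluded condition has codimension two.
In (G3) there are no parameters.

We use this one $\alpha$ for both $Z_0$ and $Z_1$, and fix a small
$\varepsilon$. Finally we add much smaller generic perturbations to $\nu$, one
for $Z_0$ and one for $Z_1$, that agree in $U$. The space of such pairs surjects
onto each factor, so a generic pair is regular for both chains.

\subsection{Localization}

\begin{lem}\label{l:local}
The pieces other than the theta pieces contribute equally to $\Omega(Z_0)$ and
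$\Omega(Z_1)$.
\end{lem}

\begin{proof}
We show that every solution on such a piece has boundary in $\{r\ge2\}$. Its
clusters have small diameter, so it then lies in $U$. There the two problems
coincide, by (P1) and the choice of data.

A piece of type A without $P$-nodes has a single cluster, which passes through
$\infty_i$. On the other pieces, by (G1) and Lemma~\ref{l:rescale}, there are
solutions only if all clusters are discs. Form the graph whose vertices are the
clusters and whose edges are the $P$-nodes. It is connected and has at most
three edges.

Some cluster lies in $\{r\ge1000\}$. For types A and D this is true of any
cluster with a heavy point. For type T the graph has first Betti number $2$ and
is not the theta graph, so it has a loop. On $\{r\le2000\}$ the chain $P$ leaves
the diagonal in the directions $\pm a$ of the frame $\tau_i$. By (G2) and
Lemma~\ref{l:rescale}, every cluster carrying a loop lies in $\{r\ge1000\}$.

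Suppose that some cluster meets $\{r<2\}$. There are at most four clusters, and
$\min(r,1000)$ is almost constant on each. We can therefore divide them into two
non-empty groups, near and far, such that $r(p)>4r(q)$ for every near point $p$
and far point $q$, and such that all clusters in $\{r\ge1000\}$ are near. By
(P2), edges between the two groups impose no condition on the far clusters.

Suppose there are $m$ far clusters, with $l$ edges among them. Then $l\le2$. If
$m=1$ then $l\le1$, since a cluster with two loops occurs only in type T and is
near. The far clusters have no heavy points. With the parameters and the near
clusters fixed, their linearized problem thus has index $3m-2l\ge1$, and so has
non-zero kernel. This is impossible at a regular point of a zero-dimensional
solution space.
\end{proof}

\begin{lem}\label{l:theta}
The contributions of a theta piece for $L_1$ and for $L_0$ differ by
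$\pm\bigl(\Theta(L_1,\tau_1)-\Theta(L_0,\tau_0)\bigr)$, with a universal sign.
\end{lem}

\begin{proof}
Write $L=L_i$, and work with one branch of the data. Identify the solution space
of each disc with $L$ by evaluation at $n_1$. Evaluation at $n_k$ then gives
diffeomorphisms $f_k,f_k'$ of $L$ close to the identity. Put
$F_k=f_k\times f_k'$. Up to a universal sign, the count is the intersection
number in $L\times L$ of $F_3^{-1}P$ with the two-chain
\[ \Gamma=P\cap F_2^{-1}P . \]
Let $N'$ be the union of $\{r\ge2\}^2$, of $\{r\ge7\}\times L$ and
$L\times\{r\ge7\}$, and of a thin closed neighbourhood of the diagonal. This
neighbourhood is chosen after $\alpha$ and before $\varepsilon$. The closure $K$
of the complement of $N'$ is a deformation retract of $C_2(L)$, and
$\partial K\subset N$.

We claim that $\Gamma\cap N'\subset\{r\ge2\}^2$. On $\{r\ge7\}\times\{r\le2\}$
the chain $\Gamma$ is empty by (P2), because the arcs $\rho$ and $f_2^{-1}\rho$
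are generically disjoint. The same holds with the factors exchanged. Near the
rest of the diagonal, use the displacement vector of \S\ref{sb:theta} as normal
coordinate. A point of $P$ has displacement $ta$. By Lemma~\ref{l:rescale}, its
image under $F_2$ has displacement
\[ ta+\varepsilon\bigl(\xi'(n_2)-\xi(n_2)+O(t)\bigr)+o(\varepsilon). \]
By (G3) this is not in $\R a$ for small $t$ and $\varepsilon$. The claim follows.

Near $\{r\ge2\}^2$ the chain $P$ and the maps $G,F_2,F_3$ do not depend on $i$.
So the intersections in $N'$ are the same for $i=0,1$.

To compute in $K$, choose $a'\ne\pm a$. On $\partial K$ the maps $G\circ F_3$ and
$G$ are close. The short geodesic homotopy between them, followed by arcs from
$\pm a$ to $a'$, gives a four-chain $E\subset\partial K$ with the same boundary as
$(F_3^{-1}P-P_{a'})\cap K$. Since $H_4(K)=0$,
\[ \langle\Gamma,F_3^{-1}P\rangle_K=\langle\Gamma,P_{a'}\rangle_K
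\pm\langle\Gamma\cap\partial K,E\rangle_{\partial K}. \]
By the claim, the last term is computed in $\{r\ge2\}^2$, so it does not depend
on $i$. The first term on the right is the triple intersection of $P$,
$F_2^{-1}P$ and $P_{a'}$. The chains $P$ and $P_{a'}$ are disjoint along
$\partial K$, so we may deform $F_2$ to the identity. This term is therefore
$\Theta(L_i,\tau_i)$.
\end{proof}

Combining the two lemmas, for small $\varepsilon$ we have
\begin{equation}\label{eq:left}
\Omega(Z_1)-\Omega(Z_0)=
\pm\kappa\bigl(\Theta(L_1,\tau_1)-\Theta(L_0,\tau_0)\bigr).
\end{equation}

\section{Closed tori and the proofs of Theorems~\ref{t:cob} and~\ref{t:main}}

\subsection{The class \texorpdfstring{$C$}{C}}\label{sb:C}

For a disc with a centre, let $s\in[0,1]$ be the proportion of its boundary
labelled $1$, measured by angle at the centre. Consider the discs with two light
points and arcs labelled $0$ and $1$. They form a family parametrized by $s$. At
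$s=0,1$ both points lie on a second disc attached at a node $n$. Adding, with
suitable signs, the two generators with $S=\{n\}$ gives a chain with boundary
$\delta_1-\delta_0$. We take this chain as $\delta_{01}$.

Choose regular data on it that are unperturbed on the central disc when $s=0,1$.
That disc is then constant. The solutions form a four-dimensional family, and
$(s,u(\text{centre}))$ defines a relative pseudocycle in $(\mathbf M,\mathbf L)$.
Its class is $C$. By (F1) its boundary covers each $L_i$ once, so
$\partial C=[L_1]-[L_0]$. This is the usual chain showing that isomorphic branes
are homologous.

\subsection{The count on \texorpdfstring{$Y$}{Y}}

\begin{lem}\label{l:Y}
For small $\varepsilon$,
$\Omega(Y)=\pm\frac b{24}\langle c_2(\tau_0,\tau_1),C\rangle$, with a universal
sign.
\end{lem}

\begin{proof}
We use product data on the four terms of \eqref{eq:Y}. Over $\zeta_{01}$ we
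extend the unperturbed data on $\zeta_0,\zeta_1$, independently of $\varepsilon$.
All discs over $\delta_{01}$ and $\zeta_{01}$ lie in one compact domain
$M_0\subset M$. Choose vector fields $X_k^s$, $s\in[0,1]$, joining $X^0_k$ to
$X^1_k$. On closed components use \eqref{eq:nu} with $X_k^s$ in place of $X_k^i$,
where $s$ is determined by the disc.

The fields $X^i_k$ were prescribed only near $L_i$. Since $M$ is open,
$(\mathbf M,\mathbf L)$ has no cohomology in degrees $\ge6$, with any constant
coefficients. We may therefore assume that $X_1^s$ has no zeros on
$[0,1]\times M_0$, and that the fields are generic away from $\mathbf L$.

\emph{The term $z'\times\zeta_{01}$.} A limit of solutions as $\varepsilon\to0$
would give a point $p\in M_0$ with $[\alpha_1]X_1^s(p)=0$. So there are no
solutions.

\emph{The term $\eta_{01}\times\zeta_0$.} The discs over $\zeta_0$ are constant
maps to $L_0$. The centres of the discs over $\eta_{01}$ sweep out a
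one-dimensional set, which generically misses $L_0$. Again there are no
solutions.

\emph{The term $\eta_1\times\zeta_{01}$.} The disc $\eta_1$ carries one regular
solution. Its centre $m$ is close to $\infty_1$ and does not lie on
$L_0\cup L_1$. We must count the discs over $\zeta_{01}$ with centre $m$. Over
$d\zeta_{01}$ all centres lie on $L_0\cup L_1$. By the argument of
Proposition~\ref{p:cocycle}(iii), the count does not change as $m$ moves in the
connected set $M\setminus(L_0\cup L_1)$. It vanishes for $m\notin M_0$.

\emph{The term $z\times\delta_{01}$.} Let $\mathbb E^\vee$ be the line bundle over
$\Mbar_{1,1}$ with fibre $H^1(\mathcal O)$. It has degree $-1/24$. Consider the
section
\[ \mathfrak s=\sum_k[\alpha_k]\otimes X_k^s \]
of $\mathbb E^\vee\otimes_\C TM$ over $z\times C$. It does not vanish over
$z\times\mathbf L$. By genericity it has finitely many zeros. They are transverse,
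lie in the top stratum and have smooth domains. By Lemma~\ref{l:rescale}, every
sequence of solutions with $\varepsilon\to0$ subconverges to one of these zeros.

At a constant torus with value $p$, the linearized operator has kernel $T_pM$ and
cokernel $\mathbb E^\vee\otimes T_pM$. The matching condition at the neck removes
the kernel. The implicit function theorem then reduces the equation to
$\mathfrak s+O(\varepsilon)=0$. Each zero thus gives exactly one solution. Its sign
is that of the zero, up to a universal sign, because the operator on the torus is
complex linear.

The count is therefore a relative Euler number. Over $\mathbf L$ the bundle is
identified with $\mathbb E^\vee\otimes\C^3$ by the framings, and $\mathfrak s$ is
pulled back from $z$. So the relative Euler class is
$c_3(\tau_0,\tau_1)+c_2(\tau_0,\tau_1)\,c_1(\mathbb E^\vee)$; higher powers of
$c_1(\mathbb E^\vee)$ vanish on $z$. Only the second term is non-zero on
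$z\times C$, and it gives $-\frac1{24}\langle c_2(\tau_0,\tau_1),C\rangle$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}\label{sb:pfmain}

By \eqref{eq:ZY}, \eqref{eq:left} and Lemmas~\ref{l:kappa} and~\ref{l:Y}, there is
a number $\beta\in\Q$, depending only on $Z$, such that
\begin{equation}\label{eq:beta}
\Theta(L_1,\tau_1)-\Theta(L_0,\tau_0)=\beta\,\langle c_2(\tau_0,\tau_1),C\rangle
\end{equation}
for all $M$, all pairs of isomorphic $\Q$-sphere branes and all special framings.

To find $\beta$, let $L_0$ be the zero section of $T^*S^3$ and $L_1$ a small
Hamiltonian push-off. Give them special framings with different defects. Since
$H_4(T^*S^3)=0$, the class $C$ is that of the cylinder between them. Hence
$\langle c_2(\tau_0,\tau_1),C\rangle=h(\tau_0)-h(\tau_1)$. By \eqref{eq:KT} the left
side of \eqref{eq:beta} is $\frac14\bigl(h(\tau_1)-h(\tau_0)\bigr)$. So
$\beta=-\frac14$.

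Now \eqref{eq:KT} and \eqref{eq:beta} give \eqref{eq:main} for special framings. The
two sides of \eqref{eq:main} change by the same amount when either framing is
changed. This proves the theorem. \qed

\begin{rem}
The value of $\beta$ has a direct explanation. The curve $\Sigma_\Theta$ has six
automorphisms, so the open end of the moduli space contributes $\Theta/6$, while the
closed end contributes $c_2/24$. The ratio is the coefficient $\frac14$ of
Theorem~\ref{t:KT}, which was obtained without holomorphic curves.
\end{rem}

\subsection{Proof of Theorem~\ref{t:cob}}

In the exact case, \cite[Theorem~2.2.2]{BC1} says that $H_*(V,L_i;\Z_2)=0$ for
$i=0,1$. So $V$ is a rational homology cobordism, $L_1$ is a $\Q$-sphere, and
$H^1(V;\Z)=0$. Thus $V$ admits a grading, which orients it. The class $w_2(V)$ vanishes
because it vanishes on $L_0$. Choose a spin structure on $V$ and give the ends the
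induced brane structures.

The ends of a compact exact cobordism of branes are isomorphic in the Fukaya category.
This is proved over $\Z_2$ in \cite{BC2} and over $\Z$ in \cite[\S1.1]{Ta}. So
Theorem~\ref{t:main} applies.

The projection $(x,y,m)\mapsto(x,m)$ makes $V$ a cycle in $(\mathbf M,\mathbf L)$ with
the same boundary as $C$. The difference of their classes comes from $H_4(M)$, on which
$c_2$ vanishes. Moreover $TV\otimes\C=\C\oplus TM|_V$, compatibly with the framings at
the ends. Therefore
\[ -\langle c_2(\tau_0,\tau_1),C\rangle=p_1(V;\tau_0,\tau_1)
=h(\tau_1)-h(\tau_0)+3\sigma(V). \]
Since $H_2(V;\Q)=0$, the signature vanishes. Substituting in \eqref{eq:main} gives
$\lambda(L_0)=\lambda(L_1)$. \qed

\section{Examples}

In this section $M$ is any Weinstein six-manifold with $c_1(M)=0$.

\subsection{Homology cobordisms that are not Lagrangian}

Let $p,q,r\ge2$ be pairwise coprime. Up to sign, the Casson invariant of the Brieskorn
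sphere $\Sigma(p,q,r)$ is half the number of conjugacy classes of irreducible $SU(2)$
representations of its fundamental group, and it is non-zero \cite{FS}. By
Theorem~\ref{t:cob}, no exact Lagrangian cobordism has ends diffeomorphic to
$\Sigma(p,q,r)$ and $S^3$.

On the other hand $\Sigma(2,5,7)$ bounds a contractible four-manifold \cite{AK}, as do
infinitely many other Brieskorn spheres \cite{CH}. Removing a ball gives a simply
connected integral homology cobordism to $S^3$. None of the restrictions of
\cite{BC1,Su,BS} excludes it.

Similarly, let $K\subset S^3$ be a slice knot whose symmetrized Alexander polynomial has
$\Delta_K''(1)\ne0$, for example the square knot. The surgeries $S^3_{1/k}(K)$, $k\ge0$,
are all smoothly homology cobordant. Their Casson invariants are $k\Delta_K''(1)/2$, so no
two of them are the ends of an exact Lagrangian cobordism.

\subsection{Branes that are not isomorphic}

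By Corollary~\ref{c:W}, the class of $24\lambda(L)$ in $\Q/\Z$ is an invariant of
isomorphism over $\Q$. For the lens space $L(p,q)$ we have $24\lambda=\pm12\,s(q,p)$, where
$s$ is the Dedekind sum \cite{Wa}. This is an integer only when $q^2\equiv-1\pmod p$. So a
Lagrangian $L(3,1)$ is never isomorphic over $\Q$ to an integral homology sphere, although
the two have the same rational Floer algebra.

Finally, suppose that two isomorphic branes are both diffeomorphic to $S^3$. Parametrize
them preserving orientation. Their differentials, read in a fixed framing of $S^3$ and in
$\Phi$, define classes in $\pi_3(U(3))=\Z$. By Corollary~\ref{c:W} these classes agree. If
the spheres are homotopic, the Gromov--Lees theorem then shows that they are regularly
homotopic through Lagrangian immersions.

\end{document}
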